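\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Soliton resolution for FPUT lattices]{Soliton resolution for Fermi--Pasta--Ulam--Tsingou lattices close to the Toda lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the long-time behavior, on the whole line, of infinite chains of particles whose interaction is a small perturbation of the Toda potential. The perturbation vanishes to a fixed high order at equilibrium and is otherwise arbitrary. The data range over a ball of exponentially localized sequences, of any radius, and no spectral condition is imposed on them. We prove that every such solution splits into finitely many solitary waves and a remainder that decays uniformly in space at a polynomial rate. The remainder converges in the energy norm to the radiation of an exact Toda solution. The proof relies on a monotonicity formula of pseudo-conformal type and on a polynomial bound for the linearized Toda flow.
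\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the asymptotic behavior of the Fermi--Pasta--Ulam--Tsingou (FPUT) lattice
\begin{equation}\label{fpu}
\dot r_n=p_{n+1}-p_n,\qquad \dot p_n=V'(r_n)-V'(r_{n-1}),\qquad n\in\mathbb Z.
\end{equation}
Here $p_n$ is the velocity of the $n$-th particle and $r_n$ is the elongation of the spring on its right. We write $u=(r,p)$. The model goes back to the numerical experiments of \cite{FPU}, whose study led Zabusky and Kruskal \cite{ZK} to the notion of soliton. For the potential
$$V_0(r)=e^{-r}-1+r$$
one gets the Toda lattice \cite{To}, which is completely integrable \cite{Fl}. Its right-moving solitons are $Q_\mu(n-\xi-c(\mu)t)$, where $\mu>0$, $\xi\in\mathbb R$, $c(\mu)=\sinh\mu/\mu$ and
\begin{equation}\label{soliton}
Q_\mu(s)=\Big(-\log\Big(1+\frac{\sinh^2\mu}{\cosh^2\mu s}\Big),\ \sinh\mu\,\big(\tanh\mu s-\tanh\mu(s-1)\big)\Big).
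\end{equation}
The left-moving ones are obtained by changing the signs of $p$ and $c$. Solitary waves, that is localized solutions depending only on $n-ct$, also exist for non-integrable potentials \cite{FW}, \cite{FP}. The soliton resolution problem asks whether every localized solution splits, as $t\to\infty$, into solitary waves and a part that disperses.

For the Toda lattice the asymptotics are given by inverse scattering, see \cite{Ka}, \cite{KT}. For other potentials two kinds of results are available. Friesecke and Pego \cite{FP} proved the asymptotic stability of small solitary waves in exponentially weighted norms, and Mizumachi \cite{Mi1}, \cite{Mi2} extended it to the energy space and to trains of waves. These theorems concern data close to the waves. They give convergence only in a region that moves with the waves, and no decay for what is left behind. The same is true of the results of Martel and Merle \cite{MM} for generalized KdV equations. On the other hand, Mielke and Patz \cite{MiPa} proved that small localized solutions disperse if $V'(r)=r+O(|r|^\beta)$ with $\beta>4$. This excludes the generic case $V'''(0)\neq0$. In that case arbitrarily small localized data can emit solitons, and the dynamics near the sound fronts $n=\pm t$ is not a perturbation of the linear one. For KdV this is the collisionless shock region of \cite{DVZ}, see also \cite{IKT}.

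The closest earlier works in spirit are those of Deift and Zhou \cite{DZ} on perturbations of the defocusing cubic Schr\"odinger equation, and of Chen, Liu and Tian \cite{CLT} on perturbations of the modified KdV equation. There the solutions carry no solitons.

Our main result gives the soliton resolution for $V=V_0+W$, under the assumption
\begin{equation}\label{W}
W\in C^3(\mathbb R),\qquad |W^{(k)}(r)|\le\eps\min(1,|r|)^m,\quad 0\le k\le 3.
\end{equation}

\begin{theorem}\label{main}
There are absolute constants $m\in\mathbb N$ and $\gamma>0$ with the following property. For all $M,\sigma>0$ there exist $\eps,C>0$ such that, if $W$ satisfies \eqref{W} and
$$|u_n(0)|\le Me^{-\sigma|n|},\qquad n\in\mathbb Z,$$
then there are at most $C$ solitary waves $R_j(t)$ of \eqref{fpu}, with distinct speeds of modulus larger than $1$, such that
\begin{equation}\label{res}
\Big\|u(t)-\sum_jR_j(t)\Big\|_{\ell^\infty}\le Ct^{-\gamma},\qquad t\ge1.
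\end{equation}
Moreover, there are a solution $u_+$ of the Toda lattice with $|u_{+,n}(0)|\le C\langle n\rangle^{-10}$, and Toda solitons $\bar Q_j(t)$ with the same speeds as the $R_j(t)$, such that
\begin{equation}\label{scat}
\Big\|\Big(u(t)-\sum_jR_j(t)\Big)-\Big(u_+(t)-\sum_j\bar Q_j(t)\Big)\Big\|_{\ell^2}\le \frac Ct,\qquad t\ge1.
\end{equation}
\end{theorem}

Near the equilibrium no small parameter is needed in the equation.

\begin{corollary}\label{small}
Let $V$ be smooth with $V(r)-V_0(r)=O(r^{m+4})$ as $r\to0$, and let $\sigma>0$. Then every solution of \eqref{fpu} with $\sup_ne^{\sigma|n|}|u_n(0)|$ small enough satisfies \eqref{res} and \eqref{scat}, with at most one solitary wave in each direction.
\end{corollary}

\begin{remark}
Data whose Lax matrix has a resonance at the edge of the spectrum are allowed. Near such data, arbitrarily small waves emerge at arbitrarily late times, and the estimates are uniform with respect to this phenomenon. By \eqref{scat}, asymptotic formulas for the Toda radiation, like the modulated oscillations of size $t^{-1/2}$ in \cite{Ka}, \cite{KT}, carry over to \eqref{fpu} up to an error $O(1/t)$.
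\end{remark}

\begin{remark}
Only the values of $W$ on a bounded interval depending on $M$ and $\sigma$ matter. So the theorem covers the polynomial chains in which $V$ is a Taylor polynomial of $V_0$ of high enough degree. The integer $m$ given by the proof is large and we have not computed it. In particular, the original chain with a cubic potential is not covered.
\end{remark}

Let us describe the proof. We pull the solution back to time zero by the Toda flow $\Phi_t$, as in Cook's method, and we show that the result converges. This requires two facts about the Toda lattice. The first is that its linearized flow grows at most polynomially. The second is a resolution with a polynomial rate, valid on the whole line and uniform in the data. To get it without analyzing the sound fronts, we remove the eigenvalues and pass to the Schur flow, for which we prove a monotonicity formula analogous to the pseudo-conformal law of Ginibre and Velo \cite{GV}. The perturbation does not decay on the solitary waves. We therefore wait until each wave has separated from the rest, which takes a time polynomial in the inverse of its size. Then we exchange it for the Toda soliton with the same speed and position.

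Section \ref{s:toda} contains the two facts about the Toda lattice. In Section \ref{s:fpu} we prove Theorem \ref{main} and Corollary \ref{small}. Appendix \ref{a:lin} gives a quantitative form of the linear stability of Toda solitons, and Appendix \ref{a:alg} contains two computations.

\medskip
\noindent{\bf Notation.} We fix $M$ and $\sigma\le1$. Constants $C$ may depend on $M$, $\sigma$ and $m$, but not on $\eps$. The symbol $\mu^{-O(1)}$ stands for $C\mu^{-k}$, where $k$ is an absolute constant that does not depend on $m$. We set
$$\|u\|_{X_k}=\sup_n\langle n\rangle^k|u_n|,\qquad X=X_{10},\qquad \|u\|_{a,\xi}=\|e^{a(n-\xi)}u_n\|_{\ell^2}.$$
Equation \eqref{fpu} is written $\dot u=F(u)=F_0(u)+F_W(u)$, where $F_0$ is the Toda vector field. It is invariant under the reflection $(r_n,p_n)\mapsto(r_{-n-1},-p_{-n})$. For $\eps$ small we have $V_0/2\le V\le2V_0$. Conservation of the energy $\sum(p_n^2/2+V(r_n))$ and Gronwall's lemma then give global solutions with
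\begin{equation}\label{apriori}
\|u(t)\|_{\ell^2}\le C,\qquad |u_n(t)|\le Me^{Ct-\sigma|n|}.
\end{equation}

\section{Asymptotics for the Toda lattice}\label{s:toda}

Throughout this section $W=0$. After some spectral preliminaries, we bound the linearized flow in \S\ref{ss:lin}. In \S\ref{ss:free} we prove decay when there are no solitons, and in \S\ref{ss:res} we put the solitons back.

\subsection{The Lax matrix and its factorizations}
With $A_n=e^{-r_n}$ the equations are
\begin{equation}\label{toda}
\dot A_n=A_n(p_n-p_{n+1}),\qquad \dot p_n=A_{n-1}-A_n.
\end{equation}
They preserve the spectrum of the Jacobi matrix $J=J(u)$,
$$(J\psi)_n=\sqrt{A_n}\,\psi_{n+1}+\sqrt{A_{n-1}}\,\psi_{n-1}+p_n\psi_n.$$
Changing $p$ into $-p$, or applying the reflection, changes the sign of the spectrum.

We recall some standard facts, see \cite{Te}. Let $u$ lie in a bounded subset of $X_k$, $k\ge4$. The spectrum consists of $[-2,2]$ and of finitely many simple eigenvalues $\pm2\cosh\mu_j$. The soliton $Q_\mu$ has the single eigenvalue $2\cosh\mu$. For $0\le\mu\le C$ the equation $J\psi=2\cosh\mu\,\psi$ has a Jost solution $\psi_n\sim e^{-\mu n}$ at $+\infty$, which depends continuously on $u$. The usual Volterra equation gives $\frac12\le e^{\mu n}\psi_n\le2$ and
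\begin{equation}\label{jost}
\Big|\frac{\psi_{n+1}}{\psi_n}-e^{-\mu}\Big|\le C\sum_{l\ge n}e^{-2\mu(l-n)}|u_l|\le C\min(n,\mu^{-1})\,n^{-k}
\end{equation}
for $n\ge n_0$, with $n_0$ uniform. The same holds at $-\infty$. Finally, the number of eigenvalues above $2$ is the number of sign changes of the Jost solution with $\mu=0$.

Let $\mathcal K=\{u:\ |u_n|\le Me^{-\sigma|n|}\}$. This is a compact subset of $X$.

\begin{lemma}\label{gap}
There are $\delta_0>0$ and $N_0$ such that the following holds for all $w$ in the $\delta_0$-neighborhood $\mathcal U$ of $\mathcal K$ in $X$. The eigenvalues of $J(w)$ outside $[-2,2]$ are at mutual distance at least $\delta_0$. For $N\ge N_0$, the eigenvalues of the restriction of $J(w)$ to $[-N,N]$ are at mutual distance at least $N^{-5}/C$.
\end{lemma}

\begin{proof}
By compactness we may work near a fixed $u_*\in\mathcal K$. Suppose that $J(u_*)$ has $q$ eigenvalues above $2$. Let $\psi$ be the Jost solution of $w$ at $+\infty$ with $\mu=0$, and choose $n_0$ so that $\psi_{-n_0}\neq0$ for $w=u_*$. There is no sign change of $\psi$ in $n\ge n_0$. There is at most one in $n\le-n_0$, since the other Jost solution is positive there. The number of sign changes in between is constant for $w$ near $u_*$, because $\psi_n=0$ implies $\psi_{n-1}\psi_{n+1}<0$. So $J(w)$ has at most $q+1$ eigenvalues above $2$. The first $q$ are close to those of $J(u_*)$, and the last one, if it exists, is close to $2$. By the min-max principle the same is true for the restrictions with $N$ large. Below $-2$ we argue in the same way.

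It remains to consider two eigenvalues $\lambda\ne\lambda'$ of the restriction with $|\lambda-\lambda'|\le N^{-2}$. By the above, both are within $N^{-2}$ of $[-2,2]$. Let $P(\lambda)$ be the solution of $JP=\lambda P$ on $[-N,N]$ with $P_{-N-1}=0$ and $P_{-N}=1$. For $\lambda\in[-2,2]$, the transfer matrix from $0$ to $n$ and its inverse are $O(\langle n\rangle)$. This follows from Gronwall's lemma, since $\sum\langle n\rangle|w_n|\le C$. Hence $|P_n|\le CN^2$ on $[-2,2]$. As $P_n$ is a polynomial of degree at most $2N$, Markov's inequality gives $|P_n'|\le CN^4$ on the $N^{-2}$-neighborhood of $[-2,2]$. By orthogonality,
$$1\le\|P(\lambda)-P(\lambda')\|_{\ell^2}\le CN^5|\lambda-\lambda'|.\qedhere$$
\end{proof}

So for $w\in\mathcal U$ there are at most $C$ eigenvalues. At most one on each side is \emph{small}, by which we mean of modulus less than $2+\delta_0$. To each eigenvalue $\pm2\cosh\mu_j$ we attach the soliton profile $Q_j$ with speed $c_j=\pm c(\mu_j)$. We fix $\theta\in(0,\frac18]$ such that any two of these speeds differ by at least $8\theta$. We shall often use the bound $|Q_\mu(s)|\le C\min(\mu^2,s^{-2})$.

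A \emph{factorization} of $u$ at level $\lambda$ is a pair of positive sequences with
\begin{equation}\label{fact}
\lambda-p_n=x_n+y_n,\qquad A_n=x_ny_{n+1}.
\end{equation}
Factorizations correspond to positive solutions of $J\psi=\lambda\psi$ through
$$x_n=\sqrt{A_n}\,\psi_{n+1}/\psi_n,\qquad y_n=\sqrt{A_{n-1}}\,\psi_{n-1}/\psi_n.$$
By \eqref{fact}, $x$ and $y$ are bounded from above and from below if $u$ and $\lambda$ are bounded. Put $b_{2n}=y_n$ and $b_{2n+1}=x_n$. If $b$ solves the Kac--van Moerbeke equation \cite{KvM}
\begin{equation}\label{kvm}
\dot b_j=b_j(b_{j+1}-b_{j-1}),
\end{equation}
then \eqref{fact} defines a solution of \eqref{toda}. By uniqueness of bounded solutions, a factorization of $u(0)$ evolves globally by \eqref{kvm} into a factorization of $u(t)$. The limits of $x$ and $y$ at $\pm\infty$ are preserved.

The shifted pair $\tilde x_n=y_{n+1}$, $\tilde y_n=x_n$ factorizes another Toda solution $\tilde u$, called the Darboux transform of $u$. We recover $u$ by
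\begin{equation}\label{back}
A_n=\tilde x_n\tilde y_n,\qquad \lambda-p_n=\tilde x_{n-1}+\tilde y_n.
\end{equation}
For instance, $\tilde u=0$ and $\tilde\psi_n=\cosh\mu(n-\xi)$ give $u=Q_\mu(\cdot-\xi)$. With $(B\phi)_n=\sqrt{x_n}\,\phi_n-\sqrt{y_{n+1}}\,\phi_{n+1}$ we have $\lambda-J=B^*B$ and $\lambda-\tilde J=BB^*$. If $\lambda>2$ is the top eigenvalue and $\psi$ is its eigenfunction, the nonzero solutions of $B^*\phi=0$ grow exponentially. In this case the spectrum of $\tilde J$ is that of $J$ with $\lambda$ removed.

\subsection{A-priori control of the linearized flow}\label{ss:lin}
We approximate the lattice by a finite one with well separated eigenvalues. Such approximations were used for random data in \cite{Ag}.

\begin{lemma}\label{poly}
Let $w\in\mathcal U$ and let $z$ solve the Toda equations linearized along the solution with data $w$. Then for $0\le t\le s$,
$$\|z(t)\|_X\le C\sum_k(1+s+|k|)^{20}|z_k(s)|.$$
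\end{lemma}

\begin{proof}
We may assume that $z(s)$ is a unit vector located at the site $k$. Gronwall's lemma gives $|z_n(t)|\le e^{Cs-|n-k|}$ for $t\in[0,s]$. Let $N=\lceil C_1(1+s+|k|)\rceil$ with $C_1$ large. It is enough to prove that $|z_n(t)|\le CN^9$ for $|n|\le N/2$.

Set $A_{-N-1}=A_N=0$ in the data $w$. Then \eqref{toda} becomes the open Toda lattice on $[-N,N]$. Its solution is bounded by isospectrality, and it differs from the original one by at most $Ce^{Cs-(N-|n|)}$ on $[0,s]$. So if $C_1$ is large, the two linearized solutions with the same value $(\delta A,\delta p)$ at time $s$ differ by at most $1$. Hence we may work with the open lattice.

Relabel its sites $1,\dots,d$, with $d=2N+1$. At time $s$, let $\lambda_i$ and $e_i$ be the eigenvalues and unit eigenvectors, and let $\omega_i=e_i(1)^2$. Denote by $g\ge N^{-5}/C$ the smallest gap, and by $\delta$ the variation in the direction $z$. At time $s$ we have $\|\delta J\|+\sum|\delta\log A_l|\le C$. Thus $|\delta\lambda_i|\le C$ and $\|\delta e_i\|\le C/g$.

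Fix $i$ and choose $l$ with $e_i(l)^2\ge1/d$. Let $J_{<l}$ and $J_{>l}$ be the restrictions of $J$ to the two sides of $l$. Then
$$e_i(l)^2=\omega_i\frac{\det(\lambda_i-J_{<l})^2}{A_1\cdots A_{l-1}},\qquad \frac{\det(\lambda-J_{<l})\det(\lambda-J_{>l})}{\det(\lambda-J)}=\sum_j\frac{e_j(l)^2}{\lambda-\lambda_j}.$$
After multiplication by $\lambda-\lambda_i$, the last sum is positive for $|\lambda-\lambda_i|\le g/4d$. So $J_{<l}$ has no eigenvalue in that interval. The first identity now gives $|\delta\log\omega_i|\le Cd^2/g\le CN^7$.

By Moser's solution \cite{Mo}, the spectral measure of the first site at time $t$ has weights proportional to $\omega_ie^{(s-t)\lambda_i}$ at the points $\lambda_i$. For $S\subset\{1,\dots,d\}$ let
$$m_S=\prod_{i\in S}\omega_ie^{(s-t)\lambda_i}\prod_{i,j\in S,\ i<j}(\lambda_i-\lambda_j)^2,\qquad D_l=\sum_{|S|=l}m_S.$$
Heine's formulas for orthogonal polynomials \cite{Sz} read
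$$A_l(t)=\frac{D_{l-1}D_{l+1}}{D_l^2},\qquad p_1(t)+\dots+p_l(t)=\frac1{D_l}\sum_{|S|=l}m_S\sum_{i\in S}\lambda_i.$$
All the $m_S$ are positive and $|\delta\log m_S|\le CN^8$. Therefore $|\delta A_l(t)|+|\delta p_l(t)|\le CN^9$.
\end{proof}

\subsection{Decay in the absence of eigenvalues}\label{ss:free}

\begin{prop}\label{free}
There is an absolute constant $\gamma_0>0$ such that, if $w$ lies in a bounded subset of $X_8$ and $J(w)$ has spectrum $[-2,2]$, then
$$\|\Phi_tw\|_{\ell^\infty}\le Ct^{-\gamma_0},\qquad t\ge1,$$
with $C$ depending only on the bounded set.
\end{prop}

\begin{proof}
\emph{Step 1: the Schur flow.} The Jost solution at level $2$ is positive and gives a factorization $(x,y)$. We claim that $|x_n-1|\le C/\langle n\rangle$. For $n\ge n_0$ this follows from \eqref{jost}. For $n\le-n_0$, the solution is the Jost solution $\psi^-$ at $-\infty$ multiplied by
$$k_1+k_2\sum_{n\le l<-n_0}\big(\sqrt{A_l}\,\psi_l^-\psi^-_{l+1}\big)^{-1}.$$
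Positivity forces $k_1>0$ and $k_2\ge0$, and the claim follows. In the same way we get a factorization $(x',y')$ of $(r,-p)$ at level $2$. Define
$$\alpha_{2n}=\frac{y_n-y_n'}{y_n+y_n'},\qquad \alpha_{2n+1}=1-\frac{y_n+y_n'}2=\frac{x_n+x_n'}2-1.$$
Then $|\alpha_j|\le\min(1-1/C,\,C/\langle j\rangle)$. Using $x_ny_{n+1}=x_n'y_{n+1}'$ we find
$$b_j=(1+\alpha_j)(1-\alpha_{j+1}).$$
These are the Geronimus relations, see \cite{Si}. Put $\Sigma_j=\alpha_{j+1}+\alpha_{j-1}$ and $\Delta_j=\alpha_{j+1}-\alpha_{j-1}$. If $\alpha$ evolves by the Schur flow
$$\dot\alpha_j=(1-\alpha_j^2)\Delta_j,$$
then $b$ solves \eqref{kvm}. So it suffices to prove the decay of $\|\alpha(t)\|_{\ell^\infty}$.

Let
$$\rho_j=-\log(1-\alpha_j^2),\qquad\pi_j=\alpha_j\alpha_{j+1},\qquad S_j=\alpha_j^2+(1-\alpha_j^2)\alpha_{j-1}\alpha_{j+1}.$$
Then
\begin{equation}\label{laws}
\dot\rho_j=2(\pi_j-\pi_{j-1}),\qquad\dot\pi_j=S_{j+1}-S_j.
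\end{equation}
In particular $\sum\rho_j$ is conserved, so the flow is global and $1-\alpha_j^2\ge1/C$. The quantity
\begin{equation}\label{H}
H=\sum_j\big(\rho_j+S_j-\alpha_j^2-\tfrac12\pi_j^2\big)
\end{equation}
is also conserved, see \S\ref{a:H}.

Let $\phi(y)=(1+e^{-y})^{-1}$, for which $|\phi''|\le\phi'$. Since $2|\pi_j|\le\rho_j+\rho_{j+1}$, the sum $\sum\phi(|j|-6s-t)\rho_j(s)$ is nonincreasing in $s$. Hence
\begin{equation}\label{tail}
\sum_{|j|\ge7t}\rho_j(t)\le C/t.
\end{equation}

\emph{Step 2: a monotonicity formula.} For $t\ge2$ let $s_j=\max(-9,\min(9,j/t))$, and set
$$\Pi=\sum_j\big(s_j^2\rho_j+2(s_j+s_{j+1})\pi_j\big)+2H,\qquad E=\sum_j\big(s_j^2\rho_j+2(s_j+s_{j+1})\pi_j+2S_j\big).$$
For constant $s_j$, expressions like $\Pi$ appear in the higher order Szeg\H o theorems of \cite{SZ}. We differentiate $\Pi$ using \eqref{laws} and sum by parts. Where $s_j=j/t$ we have $\dot s_j=-s_j/t$ and $s_{j+1}-s_j=1/t$. The remaining sites are controlled by \eqref{tail}. We get
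\begin{equation}\label{mono}
\dot\Pi=-\frac2tE+O(t^{-2}).
\end{equation}
Put $\nu_j=1-\alpha_j^2/2$ and $\omega_j=s_j\alpha_j+\nu_j\Sigma_j$. Since $2\sum S_j=\sum(\nu_j\Sigma_j^2+\frac12\alpha_j^2\Delta_j^2)$,
$$E=\sum_j\Big(\frac{\omega_j^2}{\nu_j}+s_j^2\Big(\rho_j-\frac{\alpha_j^2}{\nu_j}\Big)+\frac{\alpha_j^2\Delta_j^2}2\Big)\ge\sum_j\Big(\omega_j^2+\frac{s_j^2\alpha_j^6}{12}+\frac{\alpha_j^2\Delta_j^2}2\Big).$$
Here we used $\rho_j-\alpha_j^2/\nu_j=\sum_{k\ge3}(k^{-1}-2^{1-k})\alpha_j^{2k}$. Also,
\begin{equation}\label{PiE}
\Pi-E=\sum_j\Big(\tfrac12(\alpha_{j+1}^2-\alpha_j^2)^2+2\big(\rho_j-\alpha_j^2-\tfrac12\alpha_j^4\big)\Big)\ge\frac23\sum_j\alpha_j^6.
\end{equation}

\emph{Step 3: $E$ controls $\Pi$ up to a time derivative.} Assume that $1-\alpha_j^2\ge\beta>0$ for all $j$ and all $t\ge t_*\ge2$. We denote by $B,B_1,B_2$ constants that depend only on $\beta$. Let
$$G=\sum_j\alpha_j^3\Delta_j,\qquad Y=\sum_j(\alpha_{j+1}^2+\alpha_{j-1}^2)\Delta_j^2.$$
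Then $|G|\le C$ and
\begin{equation}\label{G}
\dot G=\sum_j(1-\alpha_j^2)\big(3\alpha_j^2\Delta_j^2-(\alpha_{j+1}^3-\alpha_{j-1}^3)\Delta_j\big)\le6E-\frac\beta2Y.
\end{equation}
Next, the definition of $\omega$ gives
\begin{equation}\label{sys}
s_j\alpha_j+2\nu_j\alpha_{j+1}=\omega_j+\nu_j\Delta_j,\qquad 2\nu_{j+1}\alpha_j+s_{j+1}\alpha_{j+1}=\omega_{j+1}-\nu_{j+1}\Delta_{j+1}.
\end{equation}
We multiply the first equation by $\alpha_{j+1}$, the second by $\alpha_j$, and subtract. The left hand side becomes $2(\alpha_{j+1}^2-\alpha_j^2)+(s_j-s_{j+1})\pi_j$. Therefore
$$\sum_j(\alpha_{j+1}^2-\alpha_j^2)^2\le B(E+Y)+Ct^{-2}.$$
If $|s_j|\le\frac12$, the determinant of \eqref{sys} has modulus at least $\frac12$, so
$$\alpha_j^6\le B(\omega_j^2+\omega_{j+1}^2+\Delta_j^4+\Delta_{j+1}^4).$$
If $|s_j|\ge\frac12$, then $\alpha_j^6$ appears in $E$. As $\sum\Delta_j^4\le2Y$, we obtain $\sum\alpha_j^6\le B(E+Y)$. Now \eqref{PiE} and \eqref{G} give
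$$\Pi\le B_1E-B_2\dot G+Ct^{-2},\qquad B_1\ge4.$$
By \eqref{mono}, the function $\tilde\Pi=\Pi+2B_2G/(B_1t)$ satisfies
$$\frac{d\tilde\Pi}{dt}\le-\frac{2}{B_1t}\tilde\Pi+Ct^{-2}.$$
Together with \eqref{PiE} this yields $\|\alpha(t)\|_{\ell^\infty}^6\le C(t_*/t)^{2/B_1}$.

We first apply this with $\beta=1/C$ and $t_*=2$, and find that $\|\alpha(t)\|_{\ell^\infty}\le\frac12$ for $t\ge C$. A second application with $\beta=\frac34$ gives an absolute exponent.
\end{proof}

\subsection{Uniform resolution}\label{ss:res}

\begin{prop}\label{todares}
There is an absolute constant $\gamma_1\in(0,\frac12]$ such that for all $w\in\mathcal U$ and $t\ge1$ there are positions $\xi_j(t)$ with
\begin{equation}\label{tres}
\Big\|\Phi_tw-\sum_jQ_j(\cdot-\xi_j(t))\Big\|_{\ell^\infty}\le Ct^{-\gamma_1},\qquad|\xi_j(t)-c_jt|\le Ct^{3/4}.
\end{equation}
\end{prop}

\begin{proof}
We remove the eigenvalues one at a time by Darboux transforms, in decreasing order of $\mu_j$. For negative eigenvalues we use the reflection. By \eqref{jost}, each step preserves boundedness in $X_k$, except that a small eigenvalue costs one power of decay. So all the intermediate data are bounded in $X_8$, and Proposition \ref{free} applies to the last one.

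We now go back. Let $\tilde u$ be obtained from $u$ by removing $\lambda=2\cosh\mu$, and assume that $\tilde u$ satisfies \eqref{tres} with an exponent $\gamma'\le\frac12$. We show that $u$ satisfies \eqref{tres} with the same exponent if $\lambda$ is not small, and with an absolute multiple of it otherwise. As there are at most two small eigenvalues, this proves the proposition. We may assume that $t$ is large. Let $\gamma''=\gamma'/k$, with $k$ a large absolute constant.

\emph{Case 1: $\mu\le t^{-\gamma''}$.} Then $\lambda$ is small. The solitons of $\tilde u$ have parameters at most $\mu$, so $\|\tilde u(t)\|_{\ell^\infty}+\lambda-2\le\eta:=Ct^{-2\gamma''}$. By \eqref{fact}, $L=\sup_n\tilde x_n$ satisfies
$$L\le2+C\eta-(1-C\eta)/L,$$
which gives $L\le1+C\sqrt\eta$. The same bound holds for $\tilde y$. Since $\tilde x_n+\tilde y_n\ge2-C\eta$, both sequences are $1+O(\sqrt\eta)$. By \eqref{back}, $\|u(t)\|_{\ell^\infty}\le Ct^{-\gamma''}$, and we can take $\xi_j=c_jt$.

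\emph{Case 2: $\mu\ge t^{-\gamma''}$.} The number $\lambda$ lies at least $\mu^2/C$ above the spectrum of $\tilde J$. Let $\psi^\pm$ be the positive solutions of $\tilde J\psi=\lambda\psi$ that decay at $\pm\infty$, and let $(x^\pm,y^\pm)$ be the corresponding factorizations. In terms of resolvents,
$$x_n^+=\tilde A_n(\lambda-\tilde J_{>n})^{-1}_{n+1,n+1},\qquad y_n^-=\tilde A_{n-1}(\lambda-\tilde J_{<n})^{-1}_{n-1,n-1},$$
\begin{equation}\label{sep}
x_n^--x_n^+=1/(\lambda-\tilde J)^{-1}_{n,n}\ge\mu^2/C.
\end{equation}
The entries $(n,l)$ of these resolvents are $O(\mu^{-2}e^{-\mu^2|n-l|/C})$, by a Neumann series. Let $u'$ be another bounded potential whose spectrum is also at least $\mu^2/C$ below $\lambda$. The resolvent identity gives
\begin{equation}\label{local}
|x_n^\pm(\tilde u)-x_n^\pm(u')|\le C\mu^{-4}\sum_le^{-\mu^2|n-l|/C}|\tilde u_l-u_l'|,
\end{equation}
and the same for $y^\pm$. For $u'=0$ we have $x^\pm=e^{\mp\mu}$.

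The solution $\tilde\psi$ associated with $(\tilde x,\tilde y)$ grows at both ends. So we can normalize $\psi^\pm$ in such a way that $\tilde\psi=\psi^++\psi^-$. With $e^{2\vartheta_n}=\psi_n^-/\psi_n^+$,
\begin{equation}\label{mix}
\tilde x_n=\frac{1-\tanh\vartheta_n}2\,x_n^++\frac{1+\tanh\vartheta_n}2\,x_n^-,
\end{equation}
and likewise for $\tilde y_n$. The three factorizations evolve by \eqref{kvm}, because $(x^\pm,y^\pm)$ are characterized by their limits. Thus $\tilde x_n$ and $x^\pm_n$ solve the same Riccati equation $\dot x=\tilde A_n-(\lambda-\tilde p_n)x+x^2$. Since $e^{2\vartheta_n}=(\tilde x_n-x_n^+)/(x_n^--\tilde x_n)$, we get
$$2\dot\vartheta_n=x_n^+-x_n^-,\qquad2(\vartheta_{n+1}-\vartheta_n)=\log(x_n^-/x_n^+)\ge\mu^2/C.$$

We first locate the sign change of $\vartheta$. At time $0$, \eqref{jost} and \eqref{local} bound $\tilde x-x^-$ in $\ell^2(n\ge0)$ and $\tilde x-x^+$ in $\ell^2(n\le0)$ by $\mu^{-O(1)}$. In view of \eqref{sep} and \eqref{mix}, $\vartheta(0)$ changes sign in $|n|\le\mu^{-O(1)}$. Hence $|\vartheta_0(0)|\le\mu^{-O(1)}$.

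Let $h_n=\vartheta_n-\mu(n-c(\mu)t)$. As $\tilde u$ is bounded in $\ell^2$, \eqref{local} bounds $\dot h_n$ and $h_{n+1}-h_n$ in $\ell^2$ by $\mu^{-O(1)}$ at all times. Integrating $\dot h$ in time and averaging over $0\le n\le t$, we deduce
$$|h_n(t)|\le\mu^{-O(1)}(t+|n|)^{1/2}.$$
If $k$ is large, $\vartheta(t)$ therefore changes sign at an integer $n_1=c(\mu)t+O(t^{3/4})$. We define $\xi$ by $\vartheta_{n_1}(t)=\mu(n_1-\xi)$.

Suppose that $|n-n_1|\le\sqrt t$. The solitons of $\tilde u$ are at distance at least $\theta t$. So \eqref{local} gives $|x_n^\pm-e^{\mp\mu}|\le\mu^{-O(1)}t^{-\gamma'}$, and then
$$|\vartheta_n-\mu(n-\xi)|\le\mu^{-O(1)}t^{-\gamma'}|n-n_1|.$$
For $k$ large the right hand side is at most $\frac\mu2|n-n_1|$. Since $\tanh'$ decays exponentially, \eqref{mix} and \eqref{back} give $|u_n-Q_\mu(n-\xi)|\le\mu^{-O(1)}t^{-\gamma'}$.

Suppose now that $|n-n_1|\ge\sqrt t$. Then $(\tilde x,\tilde y)$ is within $C/t$ of $(x^+,y^+)$ or of $(x^-,y^-)$. We use \eqref{local} with $u'$ equal to the soliton of $\tilde u$ nearest to $n$, or to $0$ if there is none. By \S\ref{a:shift}, formula \eqref{back} applied to $(x^\pm(u'),y^\pm(u'))$ gives the same soliton translated by $O(1)$. So $u$ is within $\mu^{-O(1)}t^{-\gamma'}$ of this translate.

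In both regions the error is $Ct^{-\gamma'}$ if $\lambda$ is not small, and at most $Ct^{-\gamma'/2}$ otherwise.
\end{proof}

\section{Asymptotics for the perturbed lattice}\label{s:fpu}

We now assume \eqref{W}. In \S\ref{ss:waves} we construct the solitary waves. In \S\ref{ss:capture} we show that a solution that stays near a soliton converges exponentially to one of them. The proof of Theorem \ref{main} is completed in \S\ref{ss:complete}.

\subsection{Solitary waves}\label{ss:waves}
We use the integral equation of \cite{FP}.

\begin{lemma}\label{waves}
Let $m$ be larger than an absolute constant and let $\eps$ be small. For every $0<\mu_0\le C$ there is a Lipschitz family of profiles $R_\mu=Q_\mu+Z_\mu$, $\mu_0/2\le\mu\le2\mu_0$, such that $R_\mu(n-\xi-c(\mu)t)$ solves \eqref{fpu} and
\begin{equation}\label{Z}
|Z_\mu(s)|+|\partial_sZ_\mu(s)|+|\partial_\mu Z_\mu(s)|\le C\eps\mu_0^me^{-\mu_0|s|/2}.
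\end{equation}
\end{lemma}

\begin{proof}
Let $c=c(\mu)$ and $\Lambda(s)=(1-|s|)_+$. A profile $(r,p)$ gives a solution if
\begin{equation}\label{tw}
r=c^{-2}\Lambda*V'(r),\qquad p(s)=-c^{-1}\int_{s-1}^sV'(r).
\end{equation}
Let $a=\mu_0/2$. Let $\mathcal E$ be the space of even continuous functions with finite norm $\|h\|=\sup_\xi\|h(\cdot-\xi)\|_{a,\xi}$. Note that $|h(s)|\le e^{-a|s|}\|h\|$. Denote by $r_\mu$ the first component of $Q_\mu$, and set
$$A=e^{-r_\mu},\qquad\mathcal Lh=h-c^{-2}\Lambda*(Ah).$$
The operator $c^{-2}\Lambda*$ has norm at most $c(a/2)^2/c^2<1$. The operator $h\mapsto\Lambda*((A-1)h)$ is compact. So $\mathcal L$ is Fredholm of index zero. We claim that
\begin{equation}\label{inv}
\|h\|\le\mu^{-O(1)}\|\mathcal Lh\|.
\end{equation}

Let $g=\mathcal Lh$, $h_1=h-g$ and $h_2(s)=-c^{-1}\int_{s-1}^sAh$. Then $z_n(t)=(h_1,h_2)(n-ct)$ solves the Toda equations linearized along $Q(t)=Q_\mu(\cdot-ct)$, with a source of size $C\|g\|$ in the norm $\|\cdot\|_{a,ct}$. We apply Lemma \ref{linsol} and Duhamel's formula from a time that tends to $-\infty$, and then Gronwall's lemma. This gives numbers $\beta_1,\beta_2$ such that
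$$\|z(t)-\beta_1\partial_\mu Q(t)-\beta_2\partial_\xi Q(t)\|_{a,ct}\le\mu^{-O(1)}\|g\|,\qquad0\le t\le1/c.$$
The translation $(n,t)\mapsto(n+1,t+1/c)$ leaves $z$ and $\partial_\xi Q$ invariant, and it adds $(c'(\mu)/c)\,\partial_\xi Q$ to $\partial_\mu Q$. As $c'(\mu)\ge\mu/3$, we get $|\beta_1|\le\mu^{-O(1)}\|g\|$. Next, $h_1$ is even and $r_\mu'$ is odd. Comparing the values at $s=\pm1/\mu$ gives the same bound for $\beta_2$. This proves \eqref{inv}.

For $r=r_\mu+h$, equation \eqref{tw} becomes
$$h=c^{-2}\mathcal L^{-1}\Lambda*\big(V_0'(r_\mu+h)-V_0'(r_\mu)-Ah+W'(r_\mu+h)\big).$$
Since $|r_\mu|\le C\mu^2$, the right hand side is a contraction on a ball of $\mathcal E$ of radius $\eps\mu_0^{2m}\mu_0^{-O(1)}$. On that ball its Lipschitz constant with respect to $\mu$ has the same form. Now \eqref{Z} follows from \eqref{tw}.
\end{proof}

\subsection{Capture of a solitary wave}\label{ss:capture}
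The next lemma uses the exponential weights of \cite{PW} and \cite{FP}. We need constants that are polynomial in the size of the wave, and we cannot assume that the weighted norm is small at the initial time.

\begin{lemma}\label{capture}
There is an absolute constant $K\ge10$ such that for every $C_0$ the following holds when $a>0$ is small enough. Let $4a\le\mu\le C_0$, $c=c(\mu)$, $\eps\mu^m\le a^K$, $t_0\ge a^{-K}$ and $t_0^2\le T\le\infty$. Let $u$ solve $\dot u=F(u)+f$ on $[t_0,T]$, with
$$\|u(t)\|_{\ell^\infty}\le C_0,\qquad\|u(t_0)\|_{a,0}\le e^{C_0t_0},\qquad\|f(t)\|_{a,0}\le1.$$
Assume that for each $t$ there is $\xi(t)$ with $|\xi(t)-ct|\le\theta t$ and
\begin{equation}\label{near}
|u_n(t)-Q_\mu(n-\xi(t))|\le a^K,\qquad n\ge(c-3\theta)t.
\end{equation}
Then there is a wave $R(t)$ of Lemma \ref{waves}, with $\mu_0=\mu$, whose position $\xi^+(t)$ satisfies
$$|\xi^+(t)-\xi(t)|\le1,\qquad\|u(t)-R(t)\|_{a,\xi^+(t)}\le e^{-a^5t},\qquad t_0^2\le t\le T.$$
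\end{lemma}

\begin{proof}
Let $\eta=a^K$ and $\tau=a^{-4}$. We write $O^*(y)$ for a quantity bounded by $a^{-O(1)}y$. These exponents do not depend on $K$, which is chosen larger than a fixed multiple of all of them.

By looking at an integer at distance about $1/\mu$ from $\xi$, on the side opposite to $\xi'$, we get from \eqref{soliton}
\begin{equation}\label{rigid}
\min(1,|\xi-\xi'|)\le C\mu^{-3}\sup_ne^{-a|n-\xi|}|Q_\mu(n-\xi)-Q_\mu(n-\xi')|.
\end{equation}
On a time interval of length one we compare $u$ with a Toda soliton, by Gronwall's lemma in the norm of \eqref{rigid}. Using \eqref{near} and adding up the errors, we obtain
\begin{equation}\label{speed}
\xi(t')-\xi(t)-c(t'-t)=O^*(\eta),\qquad t\le t'\le t+\tau.
\end{equation}

Let $R$ be a solitary wave whose parameter and position at time $t$ are within $\eta'$ of $\mu$ and $\xi(t)$, where $\eta\le\eta'\le\eta^{1/3}$. Let $Q$ be the Toda soliton with the same parameter and position. We denote by $\|\cdot\|$ the norm with weight $a$ centered at this moving position. By \eqref{Z}, \eqref{near} and \eqref{speed}, the difference $v=u-R$ is $O^*(\eta')$ in the region of \eqref{near} during $[t,t+\tau]$. Outside that region $v$ is bounded and the weight is exponentially small. Hence, on this interval,
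\begin{equation}\label{v}
\dot v=DF_0(Q)v+h,\qquad\|h\|\le O^*(\eta')\|v\|+O^*(e^{-a\theta t}).
\end{equation}

\emph{Step 1: the weighted norm becomes small.} Let $d(t)=\|u(t)-R_\mu(\cdot-\xi(t))\|_{a,\xi(t)}$, and use \eqref{v} with this wave and $\eta'=\eta$. The term $(DF_0(Q)-DF_0(0))v$ has norm $O^*(\eta)$. By the free estimate \eqref{freelin}, Gronwall's lemma and \eqref{speed},
$$d(t+\tau)\le\tfrac14d(t)+O^*(\eta).$$
So after at most $Ct_0$ steps we reach a time $t_1\le t_0^{3/2}$ with $d(t_1)\le\eta^{1/2}$.

\emph{Step 2: exponential convergence.} Let $\tau_k=t_1+k\tau$. We construct waves $R^k$, with parameter $\mu^k$ and position $\xi^k$ at time $\tau_k$, such that
$$d_k:=\|u(\tau_k)-R^k(\tau_k)\|_{a,\xi^k}\le4^{-k}\eta^{1/2},\qquad|\mu^k-\mu|\le O^*\Big(\sum_{l<k}d_l\Big),\qquad|\xi^k-\xi(\tau_k)|\le1.$$
Step 1 gives $R^0$. Given $R^k$, \eqref{near} and \eqref{rigid} show that $\xi^k-\xi(\tau_k)=O^*(\eta^{1/2})$. So \eqref{v} holds with $\eta'=O^*(\eta^{1/2})$. By Lemma \ref{linsol}, the linearized flow has norm $O^*(1)$ over times up to $\tau$, and there is $\beta=O^*(d_k)$ such that at time $\tau_{k+1}$
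$$\|v-\beta_1\partial_\mu Q-\beta_2\partial_\xi Q\|\le O^*\big(e^{-1/(8a)}+\eta^{1/2}\big)d_k+O^*(e^{-a\theta\tau_k}).$$
Let $R^{k+1}$ have parameter $\mu^k+\beta_1$ and position $\xi^k+\beta_2$ at time $\tau_k$. By Taylor's formula for $Q$ and by \eqref{Z},
$$\|R^{k+1}-R^k-\beta_1\partial_\mu Q-\beta_2\partial_\xi Q\|=O^*(|\beta|^2+\eta|\beta|).$$
Thus $d_{k+1}\le d_k/8+O^*(e^{-a\theta\tau_k})\le4^{-k-1}\eta^{1/2}$. The other two conditions follow from the bound on $\beta$ and from \eqref{speed}.

Let $R$ be the last of these waves, or their limit if $T=\infty$. Its parameter and position differ from those of $R^k$ on $[\tau_k,\tau_{k+1}]$ by $O^*(4^{-k}\eta^{1/2})$. So $\|u-R\|\le4^{-k}$ there. For $t\ge t_0^2$ we have $k\ge t/2\tau$, and the lemma follows.
\end{proof}

\subsection{Asymptotic completeness}\label{ss:complete}
We set $\gamma=\gamma_1/(2K)$ and fix $m\ge50/\gamma$, large enough for Lemma \ref{waves}. Let $0<\delta<\delta_0$. We shall choose a small number $\kappa$, and then $\eps$. Constants that depend on $\kappa$ are denoted by $C_\kappa$.

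\begin{proof}[Proof of Theorem \ref{main}]
We say that $T\in[0,\infty]$ is \emph{admissible} if there is a path $w(t)$, with $w(0)=u(0)$, such that for all finite $t,t'\le T$
\begin{equation}\label{B1}
\|w(t)-w(t')\|_X\le\delta\Big|\frac1{1+t}-\frac1{1+t'}\Big|,
\end{equation}
\begin{equation}\label{B2}
|u_n(t)-(\Phi_tw(t))_n|\le\eps^{1/2}\Big(\frac1{1+t}+\sup_{|k-n|\le\sqrt t}|(\Phi_tw(t))_k|^K\Big).
\end{equation}
Clearly $0$ is admissible. By \eqref{B1} and the Arzel\`a--Ascoli theorem in $\ell^2$, the supremum $T$ of the admissible times is admissible. We shall construct a new path on $[0,T]$ for which \eqref{B2} holds with $C\eps$ in place of $\eps^{1/2}$. If $T$ were finite, this path could be extended by a constant slightly beyond $T$. So this will prove that $T=\infty$.

\emph{Step 1: the shape of $u$.} Let $\mu_j$, $c_j$, $Q_j$ be attached to the eigenvalues of $J(w(T))$, where $w(\infty)$ denotes the limit of the path. By \eqref{B1}, the eigenvalues of $J(w(t))$ differ from these by $O(1/t)$, a missing eigenvalue being counted as $\pm2$. Moreover
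$$\|Q_\mu-Q_{\mu'}\|_{L^\infty}+|c(\mu)-c(\mu')|\le C|\mu^2-\mu'^2|.$$
So Proposition \ref{todares} and \eqref{B2} give, for $1\le t\le T$, positions $\xi_j(t)=c_jt+O(t^{3/4})$ with
\begin{equation}\label{shape}
\Big|u_n(t)-\sum_jQ_j(n-\xi_j(t))\Big|\le Ct^{-\gamma_1}+C\eps^{1/2}\sum_j\mu_j^{2K}\,\mathbf 1_{|n-\xi_j(t)|\le2\sqrt t}.
\end{equation}

\emph{Step 2: the solitary waves.} In each direction we rank the solitons by decreasing $\mu_j$. If $j$ has rank $l\ge1$, let
$$a_j=\kappa^{6^l}\mu_j,\qquad t_j=a_j^{-2/\gamma},\qquad e_j(t,n)=e^{-\mu_j|n-\xi_j(t)|/2}.$$
We write $i\prec j$ if $i$ moves in the same direction as $j$ and has smaller rank. In that case $\mu_i\ge1/C$, so $a_j\le C\kappa a_i^5$ and $\sqrt{t_j}\ge t_i+1$.

For every $j$ with $t_j\le T$ we construct, by induction on the rank, a solitary wave $R_j$ whose position is within $1$ of $\xi_j(t)$, and such that $v^j=u-\sum_{i\prec j}R_i-R_j$ satisfies
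\begin{equation}\label{vj}
|v^j_n(t)|\le Ce^{a_j|n-\xi_j(t)|-a_j^5t},\qquad t_j\le t\le T.
\end{equation}
By reflection we may assume $c_j>0$. We apply Lemma \ref{capture} to $u-\sum_{i\prec j}R_i$, with $\mu=\mu_j$, $a=a_j$ and $t_0=\sqrt{t_j}$. Let us check the hypotheses.

The bounds on the solution follow from \eqref{apriori}, and $\eps\mu_j^m\le a_j^K$ if $\eps$ is small in terms of $\kappa$. The source is
$$f=\sum_{i\prec j}\big(F(v^i+R_i)-F(v^i)-F(R_i)\big).$$
By \eqref{vj} it is bounded by $C\sum_{i\prec j}e^{-a_i^5t}e_i^{1/2}$. Hence
$$\|f\|_{a_j,0}\le C\sum_{i\prec j}e^{(Ca_j-a_i^5)t}\le1.$$
It remains to check \eqref{near}. Within distance $2\sqrt t$ of $\xi_i(t)$, for $i\prec j$, we have $u-R_i=O(1/t)$ by \eqref{vj}. Farther away, both $R_i$ and $Q_i(\cdot-\xi_i)$ are $O(1/t)$. The remaining solitons other than $j$ lie to the left of $(c_j-7\theta)t$. So by \eqref{shape}, the left hand side of \eqref{near} is at most $Ct^{-\gamma_1}+C\eps^{1/2}\mu_j^{2K}$. Since $t_0^{-\gamma_1}=a_j^{2K}$, this is less than $a_j^K$.

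Let $I(t)=\{j:\ t\ge t_j+1\}$ and $v=u-\sum_{j\in I(t)}R_j$. If $j\notin I(t)$, then
\begin{equation}\label{late}
\mu_j\le C_\kappa(1+t)^{-\gamma/2}.
\end{equation}
Using again \eqref{vj} near the waves of $I(t)$ and \eqref{shape} elsewhere, we conclude that
\begin{equation}\label{vdecay}
\|v(t)\|_{\ell^\infty}\le C_\kappa(1+t)^{-\gamma},\qquad0\le t\le T.
\end{equation}

\emph{Step 3: exchange with Toda solitons.} Let $\bar Q_j$ be the Toda soliton with the same speed and position as $R_j$, and let $Z_j=R_j-\bar Q_j$. With $\chi_j(t)=\min(1,(t-t_j)_+)$ we define
$$\hat u=u-\sum_j\chi_jZ_j,\qquad g=\partial_t\hat u-F_0(\hat u).$$
With sums over $I(t)$,
\begin{align*}
g={}&F_W(v)+\Big[F\big(v+\textstyle\sum R_j\big)-F(v)-\sum F(R_j)\Big]\\
&-\Big[F_0\big(v+\textstyle\sum\bar Q_j\big)-F_0(v)-\sum F_0(\bar Q_j)\Big]+g_0,
\end{align*}
where $g_0$ comes from the indices with $t_j<t<t_j+1$. We estimate each term in the norm
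$$N(g)=\sum_n(1+t+|n|)^{20}|g_n|.$$
Note that $\mu_j\ge a_j\ge t^{-\gamma/2}$ for $t\ge t_j$.

By \eqref{apriori} we have $N(v)\le C(1+t)^{21}$. So \eqref{W} and \eqref{vdecay} give
$$N(F_W(v))\le C_\kappa\eps(1+t)^{21-(m-1)\gamma}.$$
By \eqref{Z} and \eqref{late},
$$N(g_0)\le C_\kappa\eps(1+t)^{21-m\gamma/2}.$$
By \eqref{vj}, the two brackets are bounded by
$$C\sum_{j\in I(t)}e^{-a_j^5t}e_j^{1/2}+C\sum_{i\ne j\in I(t)}e_ie_j.$$
As $|\xi_i-\xi_j|\ge4\theta t$, their norm is at most $Ce^{-\sqrt t}$. They vanish for $t\le1/\kappa$. Altogether,
\begin{equation}\label{Ng}
N(g(t))\le C_\kappa\eps(1+t)^{-2}+Ce^{-\sqrt t}\,\mathbf 1_{t\ge1/\kappa}.
\end{equation}

\emph{Step 4: the new path.} Let $\hat w(t)=\Phi_{-t}\hat u(t)$. Its derivative is the value at time $0$ of the linearized solution that equals $g(t)$ at time $t$. By Gronwall's lemma $\hat w$ is locally Lipschitz in $X$. As long as $\hat w(t)\in\mathcal U$, Lemma \ref{poly} and \eqref{Ng} give
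$$\|\partial_t\hat w\|_X\le CN(g(t))\le\delta(1+t)^{-2},$$
provided that $\kappa$ and then $\eps$ are small. So $\hat w$ stays in $\mathcal U$ and satisfies \eqref{B1}.

We have $u-\Phi_t\hat w=\sum\chi_jZ_j$. Let $t\ge t_j$. If $|n-\xi_j(t)|\ge\sqrt t/2$, then $|Z_j|\le C\eps/t$. Otherwise the window in \eqref{B2} contains the integer nearest to $\xi_j(t)$. At that point $|\hat u|\ge\mu_j^2/C$ by \eqref{shape}, while $|Z_j|\le C\eps\mu_j^{2K}$ everywhere. So $\hat w$ satisfies \eqref{B2} with $C\eps$ in place of $\eps^{1/2}$, and $T=\infty$.

\emph{Step 5: conclusion.} Every soliton of $w(\infty)$ now has its wave $R_j$. The speed of $R_j$ is $c_j$, because its position is within $1$ of $\xi_j(t)$. Estimate \eqref{res} follows from \eqref{late} and \eqref{vdecay}.

Let $u_+(t)=\Phi_t\hat w(\infty)$. For $s\ge t$, Lemma \ref{poly} gives $\|\partial_s\Phi_t\hat w(s)\|_X\le CN(g(s))$. Integrating from $t$ to $\infty$ we get $\|\hat u(t)-u_+(t)\|_X\le C/t$. Finally, $\|(1-\chi_j)Z_j\|_{\ell^2}\le C_\kappa/t$ by \eqref{Z} and \eqref{late}. This proves \eqref{scat}.
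\end{proof}

\begin{proof}[Proof of Corollary \ref{small}]
Take $M=1$. By the proof of Lemma \ref{gap} with $u_*=0$, we can choose $\delta$ so that $J(w)$ has at most one eigenvalue on each side when $\|w\|_X\le2\delta$. Multiply $V-V_0$ by a smooth cutoff at a scale $\varrho$, equal to $1$ on $[-\varrho,\varrho]$. For $\varrho$ small the result satisfies \eqref{W}. For small data, conservation of energy keeps $|r_n(t)|\le\varrho/2$, and by \eqref{res} the same bound holds for the waves. So the cutoff has no effect on them. The waves correspond to the eigenvalues of $J(w(\infty))$, and $\|w(\infty)\|_X\le2\delta$.
\end{proof}

\appendix
\section{The linearized flow around a soliton}\label{a:lin}

Mizumachi and Pego \cite{MP} proved the linear stability of Toda solitons by linearizing a B\"acklund transformation, and Hoffman and Wayne \cite{HW} studied it in the limit of small amplitude. We follow the same idea and keep track of the constants.

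Let $0<a\le\mu\le C$ and $c=c(\mu)$. After interlacing $p$ and $r$, the equations linearized at $0$ become $\dot z_j=z_{j+1}-z_{j-1}$. With the weight $e^{aj/2}$ the $\ell^2$ norm grows at most like $e^{2t\sinh(a/2)}$. Since $ac-2\sinh(a/2)\ge\sinh a-2\sinh(a/2)\ge a^3/8$, free solutions satisfy
\begin{equation}\label{freelin}
\|z(t)\|_{a,\xi+ct}\le Ce^{-a^3t/8}\|z(0)\|_{a,\xi},\qquad t\ge0.
\end{equation}

Let $Q(t)=Q_\mu(\cdot-\xi-c(\mu)t)$. The derivatives $\partial_\mu Q(t)$ and $\partial_\xi Q(t)$ solve the Toda equations linearized along $Q(t)$.

\begin{lemma}\label{linsol}
For every solution $z$ of these linearized equations with $\|z(0)\|_{a,\xi}\le1$ there are $\beta_1,\beta_2$, bounded by $a^{-O(1)}$, such that
$$\|z(t)-\beta_1\partial_\mu Q(t)-\beta_2\partial_\xi Q(t)\|_{a,\xi+ct}\le a^{-O(1)}e^{-a^3t/8},\qquad t\ge0.$$
\end{lemma}

\begin{proof}
For a factorization given by $\psi$, the linearization of \eqref{fact} at fixed $\lambda$ is equivalent to
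\begin{equation}\label{linfact}
\delta x_n=-\delta p_n-\delta y_n,\qquad\psi_{n+1}^2\delta y_{n+1}-\psi_n^2\delta y_n=\psi_n^2(\delta p_n-x_n\delta r_n).
\end{equation}
We take for $\psi$ the unit eigenfunction of $J(Q(0))$, for which $\psi_n^2$ is comparable to $\mu e^{-2\mu|n-\xi|}$. The sum $L(z)=\sum\psi_n^2(\delta p_n-x_n\delta r_n)$ is the variation of the eigenvalue. So $L(\partial_\mu Q(0))=2\sinh\mu$. After subtracting $\beta_1\partial_\mu Q$ we may assume that $L(z(0))=0$.

We solve \eqref{linfact} at time $0$ by summing from $-\infty$ if $n\le\xi$, and from $+\infty$ if $n>\xi$. The kernel is $O(e^{-2\mu|n-k|})$, hence $\|(\delta x,\delta y)\|_{a,\xi}\le\mu^{-O(1)}$. Let $(\delta x,\delta y)$ evolve by the linearization of \eqref{kvm}. It induces $z(t)$, and also a variation $\tilde z(t)$ of the Darboux transform $\tilde u=0$. The latter obeys \eqref{freelin}.

At time $t$ we use \eqref{linfact} for the factorization $(\tilde x,\tilde y)$, with $\tilde\psi_n=\cosh\mu(n-\xi-ct)$ and right hand side given by $\tilde z(t)$. We now sum from the center outwards, and the kernel is again $O(e^{-2\mu|n-k|})$. The homogeneous solution $\tilde\psi_n^{-2}$ corresponds to a variation of $\xi$. By \eqref{back} there is $\beta(t)$ with
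$$\|z(t)-\beta(t)\partial_\xi Q(t)\|_{a,\xi+ct}\le\mu^{-O(1)}e^{-a^3t/8}.$$
The norm of $\partial_\xi Q(t)$ is at least $\mu^3/C$. Hence $|\beta(0)|\le\mu^{-O(1)}$, and Gronwall's lemma gives $|\beta(t')-\beta(t)|\le\mu^{-O(1)}e^{-a^3t/8}$ for $t\le t'\le t+1$. We take $\beta_2=\lim\beta(t)$.
\end{proof}

\section{Two computations}\label{a:alg}

\subsection{A conservation law of the Schur flow}\label{a:H}
We have $S_j=\alpha_j^2+\alpha_{j-1}\alpha_{j+1}-\pi_{j-1}\pi_j$, so that \eqref{H} reads
$$H=\sum\rho_j+\sum\alpha_{j-1}\alpha_{j+1}-\sum\big(\pi_{j-1}\pi_j+\tfrac12\pi_j^2\big).$$
Since $\sum\Delta_j(\alpha_{j+2}+\alpha_{j-2})=0$, the derivative of the second sum is
$$-\sum\alpha_j^2\Delta_j(\alpha_{j+2}+\alpha_{j-2}).$$
By \eqref{laws}, the derivative of the third sum is $-\sum S_j(\pi_{j+1}-\pi_{j-2})$. The terms that are cubic in $\pi$ telescope. What remains is
$$-\sum(\alpha_j^2+\alpha_{j-1}\alpha_{j+1})(\alpha_{j+1}\alpha_{j+2}-\alpha_{j-2}\alpha_{j-1})=-\sum\alpha_j^2\Delta_j(\alpha_{j+2}+\alpha_{j-2}).$$
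So $H$ is conserved.

\subsection{The Darboux transform of a soliton}\label{a:shift}
The soliton at position $\xi$ with eigenvalue $\lambda'=\zeta+\zeta^{-1}$, $0<|\zeta|<1$, is
$$A_n=\frac{\tau_{n+1}\tau_{n-1}}{\tau_n^2},\qquad p_n=(\zeta^{-1}-\zeta)\Big(\frac1{\tau_n}-\frac1{\tau_{n-1}}\Big),\qquad\tau_n=1+|\zeta|^{2(n-\xi)}.$$
Let $z=e^{\mp\mu}$ and $\lambda=z+z^{-1}>\lambda'$. Set
$$\beta=\frac{\zeta-z}{\zeta(1-z\zeta)}=\frac{z(\lambda-\lambda')}{(1-z\zeta)^2}>0,\qquad\tau_n'=1+\beta|\zeta|^{2(n-\xi)}.$$
Then
$$x_n^\pm=z\,\frac{\tau_{n-1}\tau'_{n+1}}{\tau_n\tau'_n},\qquad y_n^\pm=\frac1z\,\frac{\tau_n\tau'_{n-1}}{\tau_{n-1}\tau'_n},$$
and \eqref{back} gives the soliton with $\tau'$ in place of $\tau$. Indeed, the identities for $A$ are immediate. Those for $p$ are identities between rational functions of $|\zeta|^{2(n-\xi)}$, which are checked by comparing the residues and the value at $0$.

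So the soliton is translated by $-\log\beta/(2\log|\zeta|)$. In Proposition \ref{todares} we have $\lambda-\lambda'\ge\delta_0$, so $|\zeta-z|$ and $|1-z\zeta|$ are bounded from below. Since
$$\beta-1=\frac{z(\zeta^2-1)}{\zeta(1-z\zeta)},\qquad\frac1\beta-1=\frac{z(1-\zeta^2)}{\zeta-z},$$
we get $|\log\beta|\le C(1-\zeta^2)$, and the translation is $O(1)$.

\end{document}
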